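\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\title[A Mordell--Lang bound independent of the genus]{Green functions and the Zhang--Kawazumi invariant with applications to a Mordell--Lang bound independent of the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\begin{document}

\begin{abstract}
We show that the growth with the genus in the uniform Mordell--Lang theorem for curves is caused by a single finite set of points. A curve of genus $g\ge 2$ in characteristic zero has a set of at most $Cg$ points outside of which it meets every coset of rank $\rho$ in its Jacobian in at most $C(\rho+1)\exp(C\rho/\sqrt g)$ points, where $C$ is an absolute constant. In particular, all torsion packets of more than an absolutely bounded size together contain only $O(g)$ points. The main ingredient is a lower bound for the Arakelov--Green function by a positive semidefinite kernel, which is controlled by the Zhang--Kawazumi invariant uniformly in the Riemann surface and in its genus.
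\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a smooth projective connected curve of genus $g\ge2$ over an algebraically closed field $k$ of characteristic zero, and let $J$ be its Jacobian. For a divisor $\alpha$ of degree $1$ and a subgroup $\Lambda\subseteq J(k)$ of finite rank $\rho=\dim_{\mathbb Q}\Lambda\otimes\mathbb Q$ we put
$$X(\alpha,\Lambda)=\{P\in X(k)~|~P-\alpha\in\Lambda\}.$$
Mazur asked whether the size of this set can be bounded in terms of $g$ and $\rho$. After Vojta's work \cite{Voj91} on points of large height, the missing part was a uniform Bogomolov conjecture. In \cite{Wil21} Wilms approached it through the degeneration of the Zhang--Kawazumi invariant $\varphi$. He obtained lower bounds for the essential minimum with constants depending only on $g$.

Mazur's question was answered by Dimitrov--Gao--Habegger \cite{DGH21} and K\"uhne \cite{Kuh21}, and Yuan \cite{Yua21} gave another proof using $\varphi$. Following the work of Looper--Silverman--Wilms \cite{LSW21} over function fields, Yu--Yuan--Zhou \cite[Theorem 1.2]{YYZ26} found the explicit bound
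\begin{align}\label{equ_yyz}
\#X(\alpha,\Lambda)\le 10^{13}g^8\min\left(1+\tfrac{5}{4\sqrt g},1+\tfrac{3\log g}{g}\right)^{\rho}.
\end{align}
Every such bound has to grow with $g$, as the Weierstrass points of a hyperelliptic curve show. Our main theorem says that this growth disappears after removing one set of $O(g)$ points, which is the same for all $\alpha$ and $\Lambda$. Throughout the paper $C$ denotes a positive \emph{absolute} constant, whose value may change from one occurrence to the next.

\begin{Thm}\label{mainthm}
For every curve $X$ as above there is a set $E\subseteq X(k)$ with $\#E\le Cg$, such that
$$\#\left(X(\alpha,\Lambda)\setminus E\right)\le C(\rho+1)\exp\left(\frac{C\rho}{\sqrt g}\right)$$
for every divisor $\alpha$ of degree $1$ and every subgroup $\Lambda\subseteq J(k)$ of finite rank $\rho$.
\end{Thm}

By the hyperelliptic example, the bound for $\#E$ is optimal up to the constant. The second bound is optimal up to the constant for $\rho\le\sqrt g$, since any $\rho+1$ points lie in a coset of rank at most $\rho$. Thus, any $n\le\sqrt g$ points outside $E$ generate a group of rank at least $n/C-1$. For $\rho$ much larger than $\sqrt g\log g$ the bound (\ref{equ_yyz}) remains the better one.

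A torsion packet is an equivalence class in $X(k)$ for the relation that $P-Q$ is torsion. Baker and Poonen \cite{BP01} proved that only finitely many packets have more than two points, and by \cite[Theorem 1.4]{YYZ26} each packet has at most $3.2\cdot10^{11}g^{17/3}$ points. The case $\rho=0$ of Theorem \ref{mainthm} bounds all large packets at once.

\begin{Cor}\label{cor_packets}
There is an absolute constant $s_0$, such that the union of all torsion packets of $X$ with more than $s_0$ points has at most $Cg$ elements.
\end{Cor}

This is again optimal. For every $s$ there are curves of genus $g$ with $\lfloor (2g-2)/s\rfloor$ different packets of size at least $s$, see Section \ref{sec_proof}. For rational points we get a bound which holds simultaneously for all fields of definition and all twists.

\begin{Cor}\label{cor_rational}
Let $k=\Qb$ and let $E$ be as in Theorem \ref{mainthm}. For every number field $L$ and every model $X'$ of $X$ over $L$, with Jacobian $J'$, we have
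$$\#(X'(L)\setminus E)\le C\cdot 2^{\operatorname{rk}J'(L)}.$$
\end{Cor}

These results follow from a theorem on heights. Let $k=\Qb$. We choose a semistable model of $X$ over a number field $K$ of degree $d_K$ and write $(\cdot,\cdot)$ for Zhang's admissible pairing \cite{Zha93} divided by $d_K$. In particular, $W=\hat\omega_X^2/d_K$ does not depend on $K$. We normalize the N\'eron--Tate inner product on $J(\Qb)\otimes\mathbb R$ by $\langle D,D'\rangle=-(D,D')$ and denote its norm by $|\cdot|$. Finally, we put $x_P=P-\frac{1}{2g-2}\omega_X\in J(\Qb)\otimes\mathbb R$ for $P\in X(\Qb)$.

\begin{Thm}\label{thm_heights}
There is a set $E\subseteq X(\Qb)$ with $\#E\le Cg$ having the following properties.
\begin{enumerate}
\item[(i)] Every $P\notin E$ satisfies $|x_P|^2\ge \frac{W}{64g}>0$.
\item[(ii)] All distinct points $P_1,\dots,P_n\notin E$ satisfy
$$\left|\sum_{i=1}^n\frac{x_{P_i}}{|x_{P_i}|}\right|^2\le C\left(n+\frac{n^2}{\sqrt g}\right).$$
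\item[(iii)] For every $\alpha$ of degree $1$ and every $\Lambda$ of finite rank $\rho$, there are at most $C(\rho+1)\exp(C\rho/\sqrt g)$ points $P\notin E$ with $|P-\alpha-\lambda|^2\le\frac{W}{6400g}$ for some $\lambda\in\Lambda$.
\end{enumerate}
\end{Thm}

We will see that $W\ge (g-1)/10$, and $W$ grows at least linearly with the Faltings height by \cite[Corollary 1.4]{Wil21}. So for $\Lambda=0$ part (iii) is a uniform Bogomolov theorem for all translates of $X\setminus E$, in which both the radius and the number of points can be taken to be absolute constants.

The main work is done at the archimedean places. Let $M$ be a compact connected Riemann surface of genus $g\ge2$, with Arakelov--Green function $G$ and Zhang--Kawazumi invariant $\varphi(M)$.

\begin{Thm}\label{thm_green}
There are a real Hilbert space $H$, a map $\Phi\colon M\to H$ and a vector $h\in H$, such that
$$-\log G(x,y)\ge\langle\Phi(x),\Phi(y)\rangle-\frac1{80g}$$
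for all $x\neq y$, and such that for all $x$
$$\|\Phi(x)\|^2\le\langle\Phi(x),h\rangle+\frac{C\varphi(M)}{g}\qquad\text{and}\qquad\|h\|^2\le C\varphi(M).$$
\end{Thm}

The idea of summing Green functions over pairs of points and comparing the result with $\varphi$ is taken from \cite{LSW21} and \cite{YYZ26}. It builds on Mumford's gap principle \cite{Mum65} and on estimates by Faltings \cite{Fal84} and Elkies. In \cite{LSW21,YYZ26} the Green function is estimated for the worst configuration of points, which costs powers of $g$. In Theorem \ref{thm_green} the part of $\|\Phi(x)\|^2$ exceeding $C\varphi(M)/g$ is instead bounded by a \emph{linear} function of $\Phi(x)$. The Hodge index theorem then shows that this part matters for only $O(g)$ algebraic points.

To construct $\Phi$ we average over small circles, a device used by Favre and Rivera-Letelier \cite{FRL06}. The central estimate is Proposition \ref{pro_area}, an archimedean analogue of Cinkir's inequality \cite{Cin11} with an absolute constant. Besides Zhang's theory, we use Cinkir's inequality, Wilms' lower bound for $\hat\omega_X^2$ from \cite{Wil19}, and results from \cite{YYZ26}, most importantly their explicit Vojta inequality. We have not computed the constant $C$.

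\subsubsection*{Outline}
In Section \ref{sec_graphs} we deduce the analogue of Theorem \ref{thm_green} for metrized graphs from known results. Section \ref{sec_zk} gives two ways to bound $\varphi(M)$ from below. In Section \ref{sec_green} we construct $\Phi$ and estimate it in terms of $\varphi(M)$ and an area which measures the degeneration of $M$. We bound this area in Section \ref{sec_thin}, which completes the proof of Theorem \ref{thm_green}. Section \ref{sec_arithmetic} treats curves over number fields and proves Theorem \ref{thm_heights}. Theorem \ref{mainthm} and its corollaries are deduced in Section \ref{sec_proof}.

\section{Metrized graphs}\label{sec_graphs}
We begin with the non-archimedean places. Let $(\Gamma,K_\Gamma)$ be a polarized metrized graph of genus $g\ge2$, so that $K_\Gamma=\sum_p m_pp$ is effective of degree $2g-2$. Let $\mu$ be its admissible measure and $g_\mu$ the corresponding Green function. By \cite[Theorem 3.2]{Zha93} the function $g_\mu(x,x)+g_\mu(K_\Gamma,x)$ is constant. Zhang's invariant
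$$\epsilon(\Gamma)=\int_\Gamma g_\mu(x,x)\left((2g-2)\mu+\delta_{K_\Gamma}\right)$$
is related to his invariant $\varphi(\Gamma)$ from \cite{Zha10} by
\begin{align}\label{equ_cinkir}
0\le\epsilon(\Gamma)\le\tfrac{23g^2+11g+2}{(g-1)^2}\varphi(\Gamma)\le116\varphi(\Gamma).
\end{align}
This is a consequence of \cite[Theorem 2.11]{Cin11}, see \cite[Equation (6.1)]{Wil21}.

\begin{Lem}\label{lem_graph}
There are a real Hilbert space $H$, a map $\Phi\colon\Gamma\to H$ and $h\in H$ with
$$g_\mu(x,y)=\langle\Phi(x),\Phi(y)\rangle,\quad\|\Phi(x)\|^2\le\langle\Phi(x),h\rangle+\tfrac{116}{g}\varphi(\Gamma),\quad\|h\|^2\le116\varphi(\Gamma).$$
\end{Lem}
\begin{proof}
Orient the edges and let $\Phi(x)\in H=L^2(\Gamma)$ be the derivative of $g_\mu(x,\cdot)$. The first identity follows by partial integration. For $h=-\sum_pm_p\Phi(p)$ the difference $\|\Phi(x)\|^2-\langle\Phi(x),h\rangle$ is a constant $c$. Integrating it against $\mu$ and against $\delta_{K_\Gamma}$ gives
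$$c=\int_\Gamma g_\mu(x,x)\mu,\qquad(2g-2)c=\|h\|^2+\sum_pm_p\|\Phi(p)\|^2.$$
Hence $\|h\|^2\le(2g-2)c\le\epsilon(\Gamma)$, and we conclude by (\ref{equ_cinkir}).
\end{proof}

\section{The Zhang--Kawazumi invariant}\label{sec_zk}
In this and the next two sections we fix a compact connected Riemann surface $M$ of genus $g\ge2$ and write $\varphi=\varphi(M)$. We first express $\varphi$ as a Dirichlet energy.

We put $dd^c=\frac i\pi\partial\overline\partial$, so that $dd^c\log|z|=\delta_0$, and we write $\nu(u)=\int u\,\nu$ for a measure $\nu$. Let $H$ be the Hilbert space of real square integrable $1$-forms on $M$ with
$$\langle\alpha,\beta\rangle=\frac1{2\pi}\int_M\alpha\wedge*\beta.$$
Then $\langle du,dv\rangle=-\int u\,dd^cv$. We use the same notation $\|\cdot\|$ for the norm on $H\otimes\mathbb C$.

Choose holomorphic $1$-forms $\omega_1,\dots,\omega_g$, such that $\mu_{jk}=\frac i2\omega_j\wedge\overline\omega_k$ has integral $\delta_{jk}$, and put $\mu=\frac1g\sum_j\mu_{jj}$. In local coordinates we write $\omega_j=a_j(z)dz$, we denote the Lebesgue measure by $d^2z$, and we consider the Bergman kernel $B(x,y)=\sum_ja_j(x)\overline{a_j(y)}$. It satisfies
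\begin{align}\label{equ_bergman}
g\mu=B(x,x)d^2x,\qquad\int_M|B(x,y)|^2d^2y=B(x,x).
\end{align}
The number $B(x,x)$ is the maximum of $|a(x)|^2$ over the holomorphic forms $a\,dz$ with $\int_M|a|^2d^2z=1$. Hence it is bounded by the Bergman kernel of any open subset containing $x$. The symmetric function $g_\mu=-\log G$ satisfies
\begin{align}\label{equ_green}
dd^cg_\mu(x,\cdot)=\mu-\delta_x,\quad\mu(g_\mu(x,\cdot))=0,\quad\frac{\partial^2g_\mu}{\partial x\,\partial\overline y}=-\frac\pi2B(x,y)\quad(x\ne y),
\end{align}
and $R(x,y)=g_\mu(x,y)+\log|x-y|$ is smooth in every chart. The last identity in (\ref{equ_green}) is part of Arakelov's formula \cite{Ara74} for the curvature of the diagonal bundle on $M^2$.

The functions $U_{jk}(x)=\int g_\mu(x,y)\mu_{jk}(y)$ form a Hermitian matrix $U$, and $-dd^cU_{jk}=\mu_{jk}-\delta_{jk}\mu$. By \cite[Proposition 2.5.3]{Zha10} we have
\begin{align}\label{equ_phi}
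\varphi=2\int_{M^2}g_\mu(x,y)|B(x,y)|^2d^2x\,d^2y=2\sum_{j,k}\|dU_{jk}\|^2.
\end{align}
For a real Lipschitz function $u$ let $T(u)$ be the Hilbert--Schmidt norm of the matrix $(\mu_{jk}(u)-\delta_{jk}\mu(u))_{j,k}$.

\begin{Lem}\label{lem_bessel}
\begin{enumerate}
\item[(a)] For every real harmonic form $\beta\ne0$ we have
$$\left|\frac{\langle u\beta,\beta\rangle}{\|\beta\|^2}-\mu(u)\right|\le T(u).$$
\item[(b)] Let $\alpha_1,\dots,\alpha_n\in H$ be non-zero and pairwise orthogonal, and let $u_e$ be Lipschitz functions such that $\alpha_e-du_e$ is harmonic. Then
$$\sum_{e=1}^n\frac{T(u_e)^2}{\|\alpha_e\|^2}\le\frac\varphi2.$$
\end{enumerate}
\end{Lem}
\begin{proof}
The form $\omega=\beta+i*\beta$ is holomorphic and $\frac i2\omega\wedge\overline\omega=\beta\wedge*\beta$. So the expression in (a) is the absolute value of a Rayleigh quotient of the matrix defining $T(u)$. In (b) the entries of this matrix for $u_e$ are $\langle du_e,dU_{jk}\rangle=\langle\alpha_e,dU_{jk}\rangle$, with the pairing extended bilinearly. The claim follows from Bessel's inequality and (\ref{equ_phi}).
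\end{proof}

We also need to absorb errors of size $O(g)$ into $\varphi$. Uniform lower bounds for $\varphi$ are studied in \cite{YYZ26} and \cite{Wil26}. We include a short proof of the bound we use, without claiming that it is new.

\begin{Lem}\label{lem_linear}
We have $\varphi\ge\frac{g-1}{2}$.
\end{Lem}
\begin{proof}
Fix $x$ in a chart and put $f(y)=\frac{\partial g_\mu}{\partial x}(x,y)$. Near $x$ we have $f(y)=\frac1{2(y-x)}+\frac{\partial R}{\partial x}(x,y)$. We apply (\ref{equ_green}) and Stokes' theorem outside a shrinking disc around $x$ to get
\begin{align*}
\sum_k\frac{\partial U_{jk}}{\partial x}(x)a_k(x)&=\int_Mf(y)a_j(y)B(x,y)d^2y=-\frac1\pi\int_M\frac{\partial(a_jf^2)}{\partial\overline y}d^2y\\
&=\frac14a_j'(x)+\frac{\partial R}{\partial x}(x,x)a_j(x).
\end{align*}
Projecting to the orthogonal complement of $a=(a_1,\dots,a_g)$ shows
$$\sum_{j,k}\left|\frac{\partial U_{jk}}{\partial x}\right|^2\ge\frac{|a|^2|a'|^2-|\sum_j a_j'\overline{a_j}|^2}{16|a|^4}=\frac1{16}\frac{\partial^2\log|a|^2}{\partial x\,\partial\overline x}.$$
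As $U$ is Hermitian, the integral of the left hand side against $d^2x$ is $\frac\pi4\varphi$ by (\ref{equ_phi}). The integral of the right hand side is $\frac{\pi}{16}$ times the degree $2g-2$ of the canonical bundle.
\end{proof}

\section{Regularization of the Green function}\label{sec_green}
We now define the map $\Phi$ by averaging over circles whose size is adapted to the injectivity radius. Equip $M$ with the metric of curvature $-1$, with area form $dA$ and injectivity radius $\operatorname{inj}(x)$. We put
$$s(x)=\min(1,\sinh\operatorname{inj}(x)),\qquad\mathcal A=\int_Ms^{-2}dA\ge4\pi(g-1).$$
So $\mathcal A$ is the area of the metric $\mathfrak m$ obtained by dividing the hyperbolic length element by $s$. A hyperbolic isometry of translation length $l$ moves a point at distance $d$ from its axis by $2\operatorname{arsinh}(\sinh(l/2)\cosh d)$. Hence $\log s$ is $1$-Lipschitz for the hyperbolic metric.

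For $x\in M$ let $\zeta$ be the coordinate on a universal covering of $M$ by the unit disc which sends $0$ to $x$. As $\tanh(\operatorname{inj}(x)/2)\ge s(x)/3$, the coordinate $z=z_x=3\zeta/s(x)$ identifies $\{|z|<1\}$ with an embedded disc around $x$. It is unique up to rotation. On this disc we have
\begin{align}\label{equ_chart}
\tfrac13|dz|\le\mathfrak m\le\tfrac32|dz|,\qquad B(z,z)\le\frac1{\pi(1-|z|^2)^2}.
\end{align}
We define
$$\psi(x)=\lim_{y\to x}\left(g_\mu(x,y)+\log|z_x(y)|\right).$$
Then $\psi=\psi_0+\log(3/s)$, where $\psi_0(x)=R(x,x)+\log(\lambda(x)/2)$ in any chart in which the hyperbolic metric is $\lambda|dx|$. The function $\psi_0$ is smooth, and (\ref{equ_green}) yields
\begin{align}\label{equ_psi0}
dd^c\psi_0=\frac{dA}{2\pi}-(2g-2)\mu.
\end{align}

Let $r=\frac1{13}$ and let $\sigma_x$ be the uniform probability measure on the circle $|z_x|=r$. The function $p_x=\int g_\mu(w,\cdot)\sigma_x(w)$ is Lipschitz and satisfies $-dd^cp_x=\sigma_x-\mu$. We set $\Phi(x)=dp_x\in H$. For every Lipschitz function $u$ we obtain
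\begin{align}\label{equ_reproducing}
\langle\Phi(x),du\rangle=\sigma_x(u)-\mu(u).
\end{align}
In particular, $\langle\Phi(x),\Phi(y)\rangle$ is the integral of $g_\mu$ against $\sigma_x\times\sigma_y$.

\begin{Lem}\label{lem_smoothing}
For all $x\ne y$ we have
$$\langle\Phi(x),\Phi(y)\rangle\le g_\mu(x,y)+\frac1{80g},\qquad\|\Phi(x)\|^2\le\psi(x)+C,\qquad\psi(x)\le\sigma_x(\psi)+C.$$
\end{Lem}
\begin{proof}
By (\ref{equ_bergman}) and (\ref{equ_chart}) we have $\int_{|z|<r}\log(r/|z|)\mu\le r^2/g$. So Jensen's formula gives $\sigma_x(u)\le u(x)+cr^2/g$ whenever $dd^cu\le c\mu$ on the disc, with $c\ge0$. Applying this in both variables of $g_\mu$ proves the first inequality, since $2r^2<\frac1{80}$. Applying it in one variable and then to $g_\mu(x,\cdot)+\log|z_x|$ gives
$$\|\Phi(x)\|^2\le\sigma_x(g_\mu(x,\cdot))+\frac{r^2}g\le\psi(x)-\log r+\frac{2r^2}{g}.$$
Finally, (\ref{equ_psi0}) gives $\psi_0(x)\le\sigma_x(\psi_0)+2r^2$. As $\log s$ is $1$-Lipschitz, the third inequality follows.
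\end{proof}

The next lemma compares $\psi$ pointwise with the integrand in (\ref{equ_phi}).

\begin{Lem}\label{lem_pointwise}
For every $x\in M$ we have, using the coordinate $z_x$ at $x$,
$$\psi(x)B(x,x)\le\int_Mg_\mu(x,y)|B(x,y)|^2d^2y+C.$$
\end{Lem}
\begin{proof}
We start with a general remark. Let $u$ be continuous and subharmonic on $M\setminus\{x\}$. Suppose that $u=c+q+b$ on $0<|z|\le\frac12$, where $c$ is constant, $|b|\le C$ on the circles $|z|=\frac16$ and $|z|=\frac12$, and $q$ is continuous on $|z|\le\frac12$ and harmonic in the interior with $q(0)=0$. We claim that $|q|\le C$ on $|z|\le\frac16$. Put $q^*(t)=\max_{|z|=t}q$. The maximum principle on $M\setminus\{|z|<\frac16\}$ gives $q^*(\frac12)\le q^*(\frac16)+C$. Harnack's inequality for $q^*(\frac12)-q$ gives
$$-q^*(\tfrac12)\le q\le\tfrac12q^*(\tfrac12)\qquad\text{on }|z|\le\tfrac16.$$
These two estimates prove the claim.

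First we take $u=g_\mu(x,\cdot)$, $c=\psi(x)$ and $b=-\log|z|+p(z)-p(0)$, where $p(z)=\int_{|w|\le1/2}\log|z-w|\mu(w)$ is bounded by (\ref{equ_chart}). We get an absolute constant $C_1$ with
$$g_\mu(x,\cdot)\ge\psi(x)-C_1\qquad\text{on }|z|\le\tfrac16.$$
Next let $f(y)=\frac{\partial g_\mu}{\partial x}(x,y)$, the derivative being taken in the coordinate $z$. This function is harmonic on $M\setminus\{x\}$, and $f-\frac1{2z}$ is harmonic on the disc. Let $f_0$ be the value of the latter at $0$ and put $F=f-f_0$. The remark applies to the real and imaginary parts of $F$ and shows $|F|\le C$ on $|z|=\frac16$. By the maximum principle, $|F|\le C$ on $M\setminus\{|z|<\frac16\}$.

Choose a regular value $t\in(\psi(x)-C_1-1,\psi(x)-C_1)$ of $u=g_\mu(x,\cdot)$. The possibly empty set $\Omega=\{u<t\}$ does not meet $|z|\le\frac16$. On $\partial\Omega$ the outer normal derivative $\partial_nu$ is positive, with integral $2\pi\mu(\Omega)\le2\pi$. Hence Green's formula gives
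$$\int_\Omega(t-u)\Delta|F|^2d^2y=\int_{\partial\Omega}|F|^2\partial_nu-2\pi\int_\Omega|F|^2\mu\le C.$$
As $F$ is harmonic, $\Delta|F|^2\ge4|\partial F/\partial\overline y|^2=\pi^2|B(x,y)|^2$. Since $t-u\le0$ outside $\Omega$, we obtain from (\ref{equ_bergman})
$$tB(x,x)-\int_Mu(y)|B(x,y)|^2d^2y\le C.$$
The lemma follows because $\psi(x)\le t+C_1+1$ and $B(x,x)\le\frac1\pi$.
\end{proof}

\begin{Lem}\label{lem_integrals}
Each of the numbers
$$g\,\mu(\psi),\qquad g\int_M\|\Phi(x)\|^2\mu,\qquad\int_M\|\Phi(x)\|^2dA,\qquad\|d\psi\|^2$$
is at most $C(\varphi+\mathcal A)$.
\end{Lem}
\begin{proof}
The area element of $z_x$ at $x$ is $\frac94s^{-2}dA$. Integrating Lemma \ref{lem_pointwise} therefore gives $g\,\mu(\psi)\le\frac\varphi2+C\mathcal A$. The second bound follows by Lemma \ref{lem_smoothing}. By (\ref{equ_psi0}) we have
$$\|d\psi_0\|^2+\frac1{2\pi}\int_M\psi_0\,dA=(2g-2)\mu(\psi_0).$$
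Since $0\le\psi-\psi_0\le Cs^{-2}$, this implies
$$\|d\psi_0\|^2+\frac1{2\pi}\int_M\psi\,dA\le\varphi+C\mathcal A.$$
Now use $\psi(x)\ge\|\Phi(x)\|^2-C$ and $\|d\log s\|^2\le2g-2$.
\end{proof}

\section{The thin part of a Riemann surface}\label{sec_thin}
To finish the proof of Theorem \ref{thm_green} we have to remove $\mathcal A$ from these estimates. Up to a constant factor and an error $O(g)$, it is the total length of the long cylinders in $M$. It thus plays the role of the total length of a metrized graph.

\begin{Pro}\label{pro_area}
We have $\mathcal A\le C\varphi$.
\end{Pro}

By the collar theorem \cite[Theorem 4.1.6]{Bus92}, the set $\{s<1\}$ is a disjoint union of at most $3g-3$ cylinders around simple closed geodesics of length $l<2\operatorname{arsinh}1$. Each of them has conformal coordinates $(t,\theta)\in(-L,L)\times\mathbb R/2\pi\mathbb Z$ with $L<\pi^2/l$. In these coordinates the hyperbolic metric is $\frac{l}{2\pi}\sec(\frac{lt}{2\pi})|dt+i\,d\theta|$, and $s=\sinh(\frac l2)\sec(\frac{lt}{2\pi})$. Hence
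\begin{align}\label{equ_flat}
\tfrac14|dt+i\,d\theta|\le\mathfrak m\le\tfrac13|dt+i\,d\theta|.
\end{align}
We put $\ell=2L-2$ and call the cylinder \emph{long} if $\ell\ge\ell_0$, where $\ell_0\ge 10$ is a sufficiently large absolute constant. Then
\begin{align}\label{equ_area}
\mathcal A\le Cg+\sum_{\text{long cylinders}}\ell.
\end{align}

We associate some data to a long cylinder. Let $Z=\{|t|\le\ell/2\}$. The forms $e^{n(t+i\theta)}(dt+i\,d\theta)$ with $n\in\mathbb Z$ are an orthogonal basis of the square integrable holomorphic forms on the cylinder. Comparing Bergman kernels, we get
\begin{align}\label{equ_mass}
g\,\mu(Z)\le1+2\sum_{n\ge1}\frac{\sinh(2n(L-1))}{\sinh(2nL)}\le2.
\end{align}
Let $\alpha$ be the closed form which equals $dt/\ell$ on $Z$ and vanishes elsewhere, so that $\|\alpha\|^2=1/\ell$. We write
$$\alpha=dv+\eta,\qquad m=\ell\|\eta\|^2\in[0,1],$$
where $v$ is Lipschitz and $\eta$ is harmonic. For any harmonic form $\beta$, the mean of its $dt$-coefficient over a circle $t=\text{const}$ does not depend on $t$ and equals $\langle\alpha,\beta\rangle$. For $\beta=\eta$ this mean is $m/\ell$. Hence we can normalize $v$ so that on $Z$
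\begin{align}\label{equ_v}
v=(1-m)\frac t\ell-y_0,\qquad\eta=\frac m\ell dt+dy_0,
\end{align}
where $y_0$ has mean zero on every circle. By the mean value property in the charts $z_x$, the pointwise $\mathfrak m$-norm of a harmonic form $\beta$ is at most $C\|\beta\|$. So $|y_0|\le C\|\eta\|\le C\ell^{-1/2}$, and $v$ is $C\ell^{-1/2}$-Lipschitz for $\mathfrak m$. For $\ell_0$ large enough we conclude that
\begin{align}\label{equ_oscillation}
|y_0|\le\tfrac1{40}\quad\text{on }Z,\qquad|\sigma_x(v)-v(x)|\le\tfrac1{40}\quad\text{for all }x\in M.
\end{align}

\begin{Lem}\label{lem_mean}
If $\ell_0$ is large enough, then $T(v)<\frac1{16}$ implies $|\mu(v)|\le\frac18$.
\end{Lem}
\begin{proof}
Suppose first that $\eta\ne0$. As $\eta$ is orthogonal to $d(v^2)$, Equation (\ref{equ_v}) gives
$$\langle v\eta,\eta\rangle=\langle v\alpha,\eta\rangle=-\frac1{4\pi\ell}\left[\int_0^{2\pi}y_0^2\,d\theta\right]_{t=-\ell/2}^{t=\ell/2}.$$
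This has absolute value at most $C\|\eta\|^2/\ell$. Lemma \ref{lem_bessel}(a) then shows $|\mu(v)|\le T(v)+C/\ell$, as desired.

Now suppose that $\eta=0$. Then $Z$ separates $M$ into two parts $M_\pm$, on which $v=\pm\frac12$. Both have positive genus, since a closed geodesic is not contractible. So there is a harmonic form $\beta\ne0$ cohomologous to a closed form supported in $M_-$. On $Z\cup M_+$ we write $\beta=dy$. As $\langle\alpha,\beta\rangle=0$, we may assume that $y$ has mean zero on every circle of $Z$, and then $|y|\le C\|\beta\|$ on $Z$. The function $(v+\frac12)y$ extends by zero to a Lipschitz function on $M$, whose differential is orthogonal to $\beta$. Therefore
$$\langle(v+\tfrac12)\beta,\beta\rangle=-\langle y\alpha,\beta\rangle=-\frac1{4\pi\ell}\left[\int_0^{2\pi}y^2\,d\theta\right]_{t=-\ell/2}^{t=\ell/2}.$$
Lemma \ref{lem_bessel}(a) gives $|\mu(v)+\frac12|\le T(v)+C/\ell$. Exchanging $M_+$ and $M_-$ gives the same bound for $|\mu(v)-\frac12|$. Hence $T(v)<\frac1{16}$ does not occur in this case.
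\end{proof}

\begin{proof}[Proof of Proposition \ref{pro_area}]
We fix $\ell_0$ as above. Let $0<m_0\le\frac18$ be a parameter, on which the constants $C$ below do not depend, and assume first that $g\ge8/m_0$. We bound the sum of the lengths $\ell$ for four types of long cylinders. Forms supported on different cylinders are orthogonal, so that Bessel's inequality applies to them.

\emph{Type 1: $T(v)\ge\frac1{16}$.} Lemma \ref{lem_bessel}(b) for the forms $\alpha$ gives $\sum\ell\le128\varphi$.

\emph{Type 2: $m\ge m_0$.} Let $u=\ell/2-|t|$ on $Z$ and $u=0$ elsewhere, so that $\|du\|^2=\ell$. By (\ref{equ_v}) and (\ref{equ_mass}) we have
$$\frac{\langle u\eta,\eta\rangle}{\|\eta\|^2}\ge\frac m\ell\int_{-\ell/2}^{\ell/2}u\,dt=\frac{m\ell}4,\qquad\mu(u)\le\frac\ell g\le\frac{m_0\ell}8.$$
Hence $T(u)\ge m_0\ell/8$. Lemma \ref{lem_bessel}(b) for the forms $du$ gives $\sum\ell\le32\varphi/m_0^2$.

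\emph{Type 3: $\mu(|v-\mu(v)|)\ge\frac18$.} The form $\Phi(x)$ is exact, so $\langle\Phi(x),\alpha\rangle=\sigma_x(v)-\mu(v)$ by (\ref{equ_reproducing}). By (\ref{equ_oscillation}) and the Cauchy--Schwarz inequality we get $\int\langle\Phi(x),\alpha\rangle^2\mu\ge\frac1{100}$. Bessel's inequality reads $\sum\ell\langle\Phi(x),\alpha\rangle^2\le\|\Phi(x)\|^2$. Integrating it and using Lemma \ref{lem_integrals}, we find
$$\sum\ell\le100\int_M\|\Phi(x)\|^2\mu\le\frac Cg(\varphi+\mathcal A).$$

\emph{Type 4: all remaining long cylinders.} Here $|\mu(v)|\le\frac18$ by Lemma \ref{lem_mean}. So on $\partial Z$ we have $|v-\mu(v)|\ge\frac7{16}-\frac1{40}-\frac18>\frac14$. Thus the function
$$w=\begin{cases}\frac14&\text{on }Z,\\ \min\left(\frac14,|v-\mu(v)|\right)&\text{on }M\setminus Z\end{cases}$$
is Lipschitz. Since $dv=-\eta$ outside $Z$, and since the cylinder is not of type 2 or 3,
$$\|dw\|^2\le\|\eta\|^2\le\frac{m_0}\ell,\qquad\mu(w)\le\frac18+\frac1{2g}\le\frac3{16}.$$
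Consider the band $Y=\{L-3\le t\le L-2\}$. By (\ref{equ_flat}) its points have hyperbolic distance at most $1$ from $\{s=1\}$. So $s\ge e^{-1}$ on $Y$, and $Y$ has hyperbolic area at least $2\pi/(4e)^2$. For $x\in Y$ the measure $\sigma_x$ is supported in $Z$ by (\ref{equ_chart}) and (\ref{equ_flat}). Hence
$$\tfrac1{16}\le\sigma_x(w)-\mu(w)=\langle\Phi(x),dw\rangle\le\|\Phi(x)\|\sqrt{m_0/\ell}.$$
We square this, integrate over $Y$ and sum over the cylinders. By Lemma \ref{lem_integrals},
$$\sum\ell\le Cm_0\int_M\|\Phi(x)\|^2dA\le Cm_0(\varphi+\mathcal A).$$

Inserting the four bounds into (\ref{equ_area}) and using Lemma \ref{lem_linear}, we obtain
$$\mathcal A\le Cm_0^{-2}\varphi+Cm_0\mathcal A.$$
We now fix $m_0$ so that the last coefficient is at most $\frac12$. This proves the proposition for $g\ge8/m_0$.

Only finitely many genera remain. If $\operatorname{sys}$ denotes the length of a shortest closed geodesic, then $L<\pi^2/l$ and (\ref{equ_area}) show $\mathcal A\le Cg\max(1,\operatorname{sys}^{-1})$. On the other hand, $\varphi\ge10^{-7}g^{-5/3}\max(1,\operatorname{sys}^{-1})$ by \cite[Theorem 1.13]{YYZ26}. This settles these genera.
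\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_green}]
The lower bound for $-\log G$ is contained in Lemma \ref{lem_smoothing}. We take $h=d\psi$. The same lemma and (\ref{equ_reproducing}) give
$$\|\Phi(x)\|^2\le\sigma_x(\psi)+C=\langle\Phi(x),h\rangle+\mu(\psi)+C.$$
By Lemma \ref{lem_integrals} and Proposition \ref{pro_area} we have $\mu(\psi)\le C\varphi/g$ and $\|h\|^2\le C\varphi$. The additive constant is absorbed since $\varphi/g\ge\frac14$ by Lemma \ref{lem_linear}.
\end{proof}

\section{Arithmetic applications}\label{sec_arithmetic}
We combine the local results to prove Theorem \ref{thm_heights}. Let $X$ be defined over a number field $K$, with split semistable reduction. We first construct an exceptional set $E_K\subseteq X(K)$ for the $K$-rational points, with constants independent of $K$.

Let $v$ run over the finite places and the complex embeddings of $K$. We put $n_v=\log N(v)/d_K$ in the first case and $n_v=1/d_K$ in the second. Let $g_v$ be the Green function $g_\mu$ of the reduction graph, respectively of the Riemann surface at $v$, and let $\varphi_v\ge0$ be its $\varphi$-invariant. We evaluate functions on a reduction graph at points of $X(K)$ through the reduction map. Wilms \cite[Theorem 1.2]{Wil19}, improving a bound of de Jong \cite{dJo18}, proved that $\sum_vn_v\varphi_v\le\frac{2g+1}{g-1}W$. With Lemma \ref{lem_linear} this gives
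\begin{align}\label{equ_wilms}
\frac{g-1}2\le\sum_vn_v\varphi_v\le5W.
\end{align}

For distinct $P,Q\in X(K)$ the admissible pairing $(P,Q)$ is the sum of $\sum_vn_vg_v(P,Q)$ and of non-negative intersection multiplicities on the minimal regular model. Moreover, the adjunction formula $(P,P)=-(\omega_X,P)$ holds. We refer to \cite{Zha93} for both facts. Expanding the definition of $\langle x_P,x_Q\rangle$ and eliminating $(\omega_X,P)$ and $(\omega_X,Q)$ by adjunction, we get
\begin{align}\label{equ_mumford}
\langle x_P,x_Q\rangle+(P,Q)=\frac{|x_P|^2+|x_Q|^2}{2g}-\frac{W}{4g(g-1)}.
\end{align}

Take the orthogonal sum over all $v$ of the Hilbert spaces from Lemma \ref{lem_graph} and Theorem \ref{thm_green}, with the inner products multiplied by $n_v$. Only finitely many summands are non-zero. We obtain vectors $\Phi_P$ for $P\in X(K)$ and a vector $h$. By (\ref{equ_wilms}) there is an absolute constant $C_2$ with
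\begin{align}\label{equ_globalnorm}
\|\Phi_P\|^2\le\langle\Phi_P,h\rangle+\frac{C_2W}g,\qquad\|h\|^2\le C_2W.
\end{align}
The archimedean weights add up to $1$, so $(P,Q)\ge\langle\Phi_P,\Phi_Q\rangle-\frac1{80g}$. As $\frac1{80g}\le\frac W{8g(g-1)}$ by (\ref{equ_wilms}), Equation (\ref{equ_mumford}) implies
\begin{align}\label{equ_gap}
\langle x_P,x_Q\rangle+\langle\Phi_P,\Phi_Q\rangle\le\frac{|x_P|^2+|x_Q|^2}{2g}-\frac W{8g^2}\qquad(P\ne Q).
\end{align}
We fix an absolute integer $N\ge2$ with $N^2>32C_2(1+2N)$ and define
$$E_K=\left\{P\in X(K)~\middle|~|x_P|^2\le\frac W{64g}+\frac{\|\Phi_P\|^2}{2N}\right\}.$$

\begin{Lem}\label{lem_exceptional}
We have $\#E_K<Ng$.
\end{Lem}
\begin{proof}
Suppose that $P_1,\dots,P_n\in E_K$ are distinct with $n=Ng$, and put $S=\sum_i\Phi_{P_i}$. We sum (\ref{equ_gap}) over all ordered pairs and add the diagonal terms. Using $|\sum_ix_{P_i}|^2\ge0$, $n(n-1)\ge n^2/2$ and $1+\frac{n-1}g\le2N$, we find
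$$\|S\|^2+\frac{N^2W}{16}\le2N\sum_i|x_{P_i}|^2+\sum_i\|\Phi_{P_i}\|^2\le\frac{N^2W}{32}+2\sum_i\|\Phi_{P_i}\|^2.$$
On the other hand, (\ref{equ_globalnorm}) gives
$$2\sum_i\|\Phi_{P_i}\|^2\le2\langle S,h\rangle+2NC_2W\le\|S\|^2+C_2(1+2N)W.$$
As $W>0$, this contradicts the choice of $N$.
\end{proof}

Inequality (\ref{equ_gap}) is useful for points whose norms have ratio smaller than $g$. For very different norms we use the explicit Vojta inequality \cite[Theorem 1.9]{YYZ26}:
\begin{align}\label{equ_vojta}
|x_P|\ge10^{10}g^{7/3}\sqrt W,\quad|x_Q|\ge10^5g^{5/2}|x_P|\quad\Longrightarrow\quad\frac{\langle x_P,x_Q\rangle}{|x_P||x_Q|}\le\sqrt{\frac{1.01}g}.
\end{align}
It is stated there with $1.2\cdot10^9$ in place of $10^{10}$. The larger constant covers a factor $2$ in the normalization of the N\'eron--Tate height.

\begin{proof}[Proof of Theorem \ref{thm_heights}]
We first prove (i)--(iii) for points in $X(K)\setminus E_K$. Part (i) holds by the definition of $E_K$. We write $u_P=x_P/|x_P|$.

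Let $I\subseteq X(K)\setminus E_K$ be a finite set on which the norms $|x_P|$ vary by a factor of at most $q\ge1$. We divide (\ref{equ_gap}) by $|x_P||x_Q|$, sum over the pairs in $I$ and use $\|\Phi_P\|^2\le2N|x_P|^2$ for the diagonal terms. This gives
\begin{align}\label{equ_scale}
\Big|\sum_{P\in I}u_P\Big|^2\le(1+2N)\#I+\frac{q+q^{-1}}{2g}(\#I)^2.
\end{align}

(ii) For $j\ge0$ let $I_j$ be the set of those $P_i$ with
$$g^{j/2}\le|x_{P_i}|\cdot\left(\tfrac{W}{64g}\right)^{-1/2}<g^{(j+1)/2}.$$
We apply (\ref{equ_scale}) to $I_j$ with $q=\sqrt g$, for which $\frac{q+q^{-1}}{2g}\le\frac1{\sqrt g}$. Since $g^{40}\ge10^{11}g^3$, the hypotheses of (\ref{equ_vojta}) hold for $P\in I_j$ and $Q\in I_{j'}$ if $j\ge81$ and $j'\ge j+81$. Divide the indices $j$ into $162$ classes: the singletons $\{0\},\dots,\{80\}$ and the residue classes modulo $81$ of the indices $j\ge81$. If $I$ is the union of the sets $I_j$ in one class, then
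$$\Big|\sum_{P\in I}u_P\Big|^2\le(1+2N)\#I+\frac{1.01}{\sqrt g}(\#I)^2.$$
The Cauchy--Schwarz inequality over the classes proves (ii). We denote the resulting absolute constant by $C_3$.

(iii) Let $P_1,\dots,P_n$ be distinct points as in (iii), with $n\ge1$. Let $V$ be the real span of $\Lambda$ and $\alpha-\frac1{2g-2}\omega_X$, of dimension $d\le\rho+1$. By (i) each $u_{P_i}$ has distance at most $\frac1{10}$ from $V$. Let $u_i'\in V$ be the unit vector in the direction of its projection. We distinguish two cases.

Assume that $\sqrt g\ge16C_3$, and define $\delta>0$ by $\delta^2=\max(\frac1{2d},\frac{8C_3}{\sqrt g})\le\frac12$. For a unit vector $e\in V$ let $n(e)$ be the number of indices with $\langle u_i',e\rangle\ge\delta$. These indices satisfy $\langle u_{P_i},e\rangle\ge\delta/2$. So (ii) gives
$$\frac{\delta^2}4n(e)^2\le C_3n(e)+\frac{\delta^2}8n(e)^2,$$
and hence $n(e)\le16C_3d$. Now let $e=\xi/|\xi|$ for a standard Gaussian vector $\xi\in V$. We have $\langle u_i',e\rangle\ge\delta$ as soon as $\langle u_i',\xi\rangle\ge2\delta\sqrt d$ and the component of $\xi$ orthogonal to $u_i'$ has squared norm at most $2d$. These two events are independent. The first has probability at least $C^{-1}\exp(-4\delta^2d)$, and the second at least $\frac12$. Taking the expectation of $n(e)$ yields
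$$n\le Cd\exp(4\delta^2d)\le C(\rho+1)\exp(C\rho/\sqrt g).$$

Assume now that $\sqrt g<16C_3$, so that $g$ is bounded. It suffices to show $n\le C^d$. Choose at most $C^d$ unit vectors $e\in V$, such that every unit vector of $V$ has angle at most $0.2$ with one of them. Then every $u_{P_i}$ lies in one of the caps $\langle u,e\rangle\ge0.95$. Two unit vectors in the same cap have inner product at least $0.8>\sqrt{1.01/g}$. By (i) and (\ref{equ_vojta}), the norms of the points belonging to one cap therefore lie in two intervals of the form $[a,10^{11}g^3a]$. These are covered by a bounded number of intervals $[a,2a]$. For the set $I$ of points in one cap and one such interval, (\ref{equ_scale}) gives
$$0.9(\#I)^2\le(1+2N)\#I+\tfrac58(\#I)^2.$$
So $\#I\le4(1+2N)$, and $n\le C^d$ follows.

It remains to pass to $\Qb$. Identify the subsets of $X(\Qb)$ with the points of the compact space $\{0,1\}^{X(\Qb)}$. Let $\mathcal E_K$ consist of the sets $E$ with $\#E\le Ng$, such that (i)--(iii) hold for the points of $X(K)\setminus E$ with the constants just obtained. A violation of these conditions involves only finitely many points, so $\mathcal E_K$ is closed. It contains $E_K$ by Lemma \ref{lem_exceptional}. Since $W$ and the norms are invariant under base change, $\mathcal E_{K'}\subseteq\mathcal E_K$ for $K\subseteq K'$. By compactness some set $E$ belongs to all $\mathcal E_K$.
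\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{sec_proof}
The general case reduces to Theorem \ref{thm_heights} by specialization. For a finite non-empty set $I\subseteq X(k)$ let $\operatorname{rk}I$ be the rank of the group generated by the differences $P-Q$ with $P,Q\in I$.

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $b(\rho)$ denote the bound in Theorem \ref{thm_heights}(iii), which increases with $\rho$. It suffices to find $E$ with $\#E\le Ng$, such that $\#I\le b(\operatorname{rk}I)$ for every finite non-empty set $I\subseteq X(k)\setminus E$. By the compactness argument above, it is enough to do this for the subsets $I$ of one finite set $\Sigma\subseteq X(k)$.

Spread $X$ out to a smooth projective family of curves over an integral $\Qb$-variety, such that the points of $\Sigma$ extend to disjoint sections, and take the fiber at a $\Qb$-point. Specialization is injective on $\Sigma$. It does not increase $\operatorname{rk}I$, since it preserves all relations among the differences in the relative Jacobian. So we may take for $E$ the set of points of $\Sigma$ which specialize into the exceptional set given by Theorem \ref{thm_heights} for this fiber.
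\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_packets}]
By Theorem \ref{mainthm} with $\Lambda=J(k)_{\mathrm{tors}}$, every packet has at most $C_4$ points outside $E$, for an absolute constant $C_4$. A packet with more than $s_0=2C_4$ points therefore has at least half of its points in $E$. As the packets are disjoint, their union has at most $2\#E$ elements.
\end{proof}

To see that many large packets can occur, take a double cover $\pi\colon X\to Y$ of an elliptic curve branched at $y_1,\dots,y_{2g-2}$. The ramification points satisfy $2(P_i-P_j)=\pi^*(y_i-y_j)$. So $P_i$ and $P_j$ lie in the same packet exactly if $y_i-y_j$ is torsion. It remains to choose $s$ branch points in each of $\lfloor(2g-2)/s\rfloor$ different cosets of $Y(k)_{\mathrm{tors}}$.

\begin{proof}[Proof of Corollary \ref{cor_rational}]
We may assume that there is a point $\alpha\in X'(L)$. Then $X'(L)\subseteq X(\alpha,J'(L))$. If $g$ exceeds a suitable absolute constant, the bound in Theorem \ref{mainthm} is at most $C(\rho+1)(3/2)^\rho\le C\cdot2^\rho$. For the finitely many other genera we use (\ref{equ_yyz}) and $1+\frac5{4\sqrt2}<2$.
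\end{proof}

\end{document}
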